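\documentclass[11pt,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{mathtools,amssymb}
\usepackage{enumitem}
\usepackage[margin=27mm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{maintheorem}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\makeatletter
\renewcommand{\paragraph}{\@startsection{paragraph}{4}
  {\z@}{-.9\baselineskip}{.35\baselineskip}
  {\normalfont\normalsize\bfseries}}
\makeatother

\DeclareMathOperator*{\Av}{Av}
\DeclareMathOperator{\Var}{Var}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}

\begin{document}

\title[Divergence of Passage-Time Fluctuations]{Divergence of
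Passage-Time Fluctuations\\ in Every Dimension via Abel Sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the variance of the passage time \(T(0,x)\) in
first-passage percolation on \(\mathbb Z^d\) diverges for every
\(d\geqslant2\). It is at least \(\exp(c\sqrt{\log|x|})\), uniformly in
the direction of \(x\), and no interval of this length contains
\(T(0,x)\) with probability greater than \(\exp(-c\sqrt{\log|x|})\).
The only hypothesis is that the edges of minimal weight are subcritical.
The earlier variance bounds valid in all directions were a constant for
\(d\geqslant3\), due to Kesten, and \(c\log|x|\) for \(d=2\), due to
Newman and Piza. Our estimates survive conditioning on the geodesic and on
all weights outside it. They also hold for directed last-passage
percolation with any atomless weight law. Both models are treated by a
mass criterion for decreasing subsets of a cube, whose geometric input is
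that two vertices are joined by only one optimal path.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Pemantle and Peres~\cite{PP} and Newman and Piza~\cite{NP} proved that
passage-time fluctuations diverge in planar first-passage percolation.
They left open whether the same is true in dimensions three and higher;
the problem is discussed in~\cite[Chapter~3]{ADH}. We show that it is
true in every dimension, and that the fluctuations grow faster than any
power of the logarithm of the distance.

Fix \(d\geqslant2\). Give the nearest-neighbour edges of \(\mathbb Z^d\)
independent weights \(t_e\) with a common law \(\nu\) on \([0,\infty)\).
The passage time from \(0\) to \(x\) is
\[
 T(0,x):=\inf_{\gamma}\sum_{e\in\gamma}t_e,
\]
where \(\gamma\) runs over the self-avoiding paths from \(0\) to \(x\).
A minimizing path is a geodesic. Write \(|x|\) for the \(\ell^1\)-norm
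and \(p_c\) for the critical probability of bond percolation on
\(\mathbb Z^d\). A random variable that is not square-integrable is
assigned infinite variance.

\begin{defi}\label{def:admissible}
The law \(\nu\) is \emph{admissible} if \(\nu(\{t_0\})<p_c\), where
\(t_0\) is the least point of its support.
\end{defi}

Every atomless law is admissible, in particular the exponential and
uniform laws. The atom at \(t_0\) has to be restricted in some way: when
it is large, the variance is bounded in a cone of directions~\cite{Z08}.
For admissible laws, the classical bounds are the following.

\begin{thm}[\cite{K93,NP}]\label{thm:classical}
Let \(\nu\) be admissible, with finite second moment. There are
\(c,C>0\) such that, for all large \(n\) and \(|x|\):
\begin{enumerate}[label=\textup{(\roman*)}]
\item \(c\leqslant\Var T(0,(n,0,\dots,0))\leqslant Cn\) for every
\(d\geqslant2\);
\item \(\Var T(0,x)\geqslant c\log|x|\) for \(d=2\).
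\end{enumerate}
\end{thm}

To our knowledge, the orders of these two lower bounds have not been
improved without assumptions on the direction or on the limit shape.
Our first result improves both.

\begin{maintheorem}\label{thm:variance}
For every \(d\geqslant2\) there is \(c_d>0\) such that, for every
admissible law \(\nu\) and all \(x\in\mathbb Z^d\) with
\(|x|\geqslant n_0(d,\nu)\),
\[
 \Var T(0,x)\geqslant\exp\bigl(c_d\sqrt{\log|x|}\bigr).
\]
\end{maintheorem}

\paragraph{Conditioning on the geodesic}
The variance bound comes from a small-ball estimate, which remains valid
when nearly all of the environment is revealed. Let \(\Gamma\) be the
geodesic from \(0\) to \(x\). It is almost surely unique if \(\nu\) has no
atoms; otherwise we break ties by the rule of
Section~\ref{sec:optimal}. Let \(\mathcal F_x\) be the \(\sigma\)-field
generated by \(\Gamma\) and the weights of the edges outside \(\Gamma\).

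\begin{maintheorem}\label{thm:small-ball}
Under the hypotheses of Main Theorem~\ref{thm:variance}, every real
\(\mathcal F_x\)-measurable random variable \(Y\) satisfies
\begin{equation}\label{eq:small-ball}
 \PP\Bigl(|T(0,x)-Y|\leqslant e^{c_d\sqrt{\log|x|}}\Bigr)
 \leqslant e^{-c_d\sqrt{\log|x|}}.
\end{equation}
\end{maintheorem}

Taking \(Y\) constant shows that no centring makes \(T(0,x)\) tight along
any sequence \(x\to\infty\). Taking \(Y=\EE[T(0,x)\mid\mathcal F_x]\), in
the square-integrable case, shows that the variance bound holds already
for the component of \(T(0,x)\) orthogonal to \(L^2(\mathcal F_x)\).

\paragraph{Directed paths}
Give the vertices of \(\mathbb Z_{\geqslant0}^d\) independent, identically
distributed real weights \(\xi_v\). The last-passage time is
\[
 T^\uparrow(x):=\max_\gamma\sum_{v\in\gamma\setminus\{0\}}\xi_v,
\]
where \(\gamma\) runs over the paths from \(0\) to \(x\) whose steps are
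standard basis vectors. Up to sign, this is the ground-state energy of a
directed polymer in \(d-1\) transversal dimensions.

\begin{thm}\label{thm:lpp}
Let \(d\geqslant2\), and suppose that the law of \(\xi_v\) has no atoms.
For all \(x\in\mathbb Z_{\geqslant0}^d\) with \(|x|\) sufficiently large,
the conclusions of Main Theorems~\ref{thm:variance}
and~\ref{thm:small-ball} hold for \(T^\uparrow(x)\). Here
\(\mathcal F_x\) is generated by the maximizing path and the weights
outside it.
\end{thm}

It has been argued in physics that the strong-coupling phase of the
Kardar--Parisi--Zhang equation has a finite upper critical dimension; see,
for instance,~\cite{LK}. Theorem~\ref{thm:lpp} excludes bounded and
polylogarithmic ground-state fluctuations in every dimension. Our bounds
are smaller than any power of \(|x|\), so they do not show that the
fluctuation exponent is positive.

\paragraph{Proof strategy}
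The planar arguments perturb the weights in a deterministic region, by an
amount that decays with the distance from the origin. In dimensions three
and higher, such a perturbation guarantees only a bounded change of
\(T(0,x)\) at bounded cost. We lower weights on the geodesic itself. This
preserves the geodesic, but lowering \(J\) weights may multiply the density
of the environment by a factor exponential in \(J\). The task is to make
that factor much smaller.

Our argument has parallels with the method by which Guo~\cite[Sections~3 and~5]{Guo} proves
central limit theorems for common zeros of Gaussian holomorphic sections.
There, all independent blocks of randomness but one are frozen. The
frozen blocks form a complicated random current, but its total mass is
deterministic. This mass controls operations performed in the free block
alone, and makes it possible to truncate the chaos expansion, and to
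form its Abel sums, one block at a time.

In our setting we freeze a path and the weights off it, and the weights on
an initial segment of the path form the free block. The deterministic mass
is the number of optimal paths between two vertices, which is at most one
in every environment. Hence only polynomially many paths from \(0\) to
\(x\) are optimal both before and after their \(j\)-th step. We use no
Gaussian structure, and sum the powers of a
transfer operator that lowers weights in the free block. The mass bound
shows that the resulting Abel sum \(W_j\) is at most polynomial in \(|x|\).

The new step is a dichotomy. Lower a group of weights at a random position
along the geodesic. If some of the later sums \(W_j\) increase only a
little, the Abel sums bound the density of the modified environment. If
nearly all of them increase substantially, the sequence \((\log W_j)_j\)
acquires a jump. This sequence has range \(O(\log|x|)\), so a jump of size
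\(C\sqrt{\log|x|}\) can be nearly located from the modified environment
alone. Modifications at different positions then have nearly disjoint
images, which forces the second case to be rare. We can thus double the
number of lowered weights, with no increase in the density bound, by
lengthening the segment by a factor \(\exp(O(\sqrt{\log|x|}))\). There is
room for \(c\sqrt{\log|x|}\) doublings. Finally, a stopping rule converts
the density bound into a small-ball estimate.

\paragraph{Related results}
The upper bound in Theorem~\ref{thm:classical}\textup{(i)} was improved to
\(Cn/\log n\) by Benjamini, Kalai and Schramm~\cite{BKS} for two-valued
weights, and by Damron, Hanson and Sosoe~\cite{DHS} for general laws under
a moment condition. Wehr and Aizenman~\cite{WA} bounded the fluctuation
exponent from below in terms of the wandering exponent. Their inequality
gives no information at the wandering scales expected for
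\(d\geqslant3\). In the plane, Newman and Piza~\cite{NP} obtained a
positive exponent in directions where the limit shape is curved.

Planar fluctuations of order at least \(\sqrt{\log|x|}\) in probability
were proved for exponential weights in~\cite{PP}, and for wider classes by
Chatterjee~\cite{Ch}, Bates and Chatterjee~\cite{BC}, and Damron, Hanson,
Houdr\'e and Xu~\cite{DHHX}. For absolutely continuous weights in the
plane, Elboim~\cite{El} bounded the probability of a unit interval by
\(C/\sqrt{\log|x|}\). In general dimension, Zhang~\cite{Z06} and
Nakajima~\cite{N19,N20} proved divergence of shape fluctuations and of
non-random fluctuations. These statements do not bound the variance of a
point-to-point time from below. On certain graphs of exponential growth,
point-to-sphere times are tight~\cite{BZ}.

Several of our tools have precedents. Modifying weights along a geodesic
is a standard device; see van den Berg and Kesten~\cite{vdBK}. Weighing the
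probability of a rare favourable region against the number of its possible
positions appears in the front heuristics of Brunet, Derrida, Mueller and
Munier~\cite{BDMM} and in Junk's work on polymers in weak
disorder~\cite{Junk}. The use of a geometric series of iterates to build a
majorant \(W\) with \(\mathsf GW\leqslant2W\) is due to Rubio de
Francia~\cite{RdF}. The only result on percolation used in our proofs is
Kesten's estimate, stated as Theorem~\ref{thm:kesten}.

\paragraph{Organization}
The mass criterion is formulated in Section~\ref{sec:criterion}.
Section~\ref{sec:abel} introduces the transfer operators and their Abel
sums, and Section~\ref{sec:jump} contains the deterministic argument that
locates a jump. Section~\ref{sec:doubling} combines them in the doubling
construction. The stopping rule of Section~\ref{sec:stopping} completes
the proof of the criterion. In Section~\ref{sec:verification} we check its
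hypotheses for both percolation models.

\section{A mass criterion}\label{sec:criterion}

The criterion involves \(n\) free coordinates and a frozen parameter. In
the applications, the free coordinates encode the first \(n\) weights of a
path, and the parameter records the path and all other weights.

Write \([n]:=\{1,\dots,n\}\). Let \((Z,\mathfrak m)\) be a
\(\sigma\)-finite measure space, and set
\[
 \Omega:=Z\times(0,1)^n,\qquad \mu:=\mathfrak m\otimes\mathrm{Leb}.
\]
Points of \(\Omega\) are written \(\omega=(\zeta,u)\). A measurable set
\(D\subset\Omega\) is \emph{decreasing} if \((\zeta,u)\in D\) implies
\((\zeta,v)\in D\) whenever \(0<v_i\leqslant u_i\) for all \(i\). For such
a set and \(j\in[n]\), define
\[
\begin{aligned}
 D_j^-&:=\{(\zeta,u):(\zeta,v)\in D\text{ for some }v
      \text{ with }v_i=u_i\text{ for all }i\leqslant j\},\\
 D_j^+&:=\{(\zeta,u):(\zeta,v)\in D\text{ for some }v
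      \text{ with }v_i=u_i\text{ for all }i>j\}.
\end{aligned}
\]
Both sets are decreasing and contain \(D\). They are measurable, because
the unconstrained coordinates of \(v\) may all be taken equal to \(1/k\)
for some integer \(k\geqslant2\).

\begin{thm}\label{thm:criterion}
For every \(\alpha\geqslant1\) there is \(c_\alpha>0\) with the following
property. Let \(\kappa,\delta,p\in(0,1)\), \(\eta>0\), and
\(n\geqslant n_0(\alpha,\kappa,\delta)\). Let \(D\subset\Omega\) be
decreasing with \(\mu(D)=1\), and let \(\PP\) be the restriction of
\(\mu\) to \(D\). Set
\[
 X(\zeta,u):=X_0(\zeta)+\sum_{i=1}^nq(u_i),
\]
where \(X_0:Z\to\mathbb R\) is measurable and \(q:(0,1)\to\mathbb R\) is
nondecreasing. Assume:
\begin{enumerate}
\item[\textup{(PM)}] \(\mu(D_j^-\cap D_j^+)\leqslant n^\alpha\) for every
\(j\in[n]\).
\item[\textup{(HC)}] \(q(v)-q(\kappa v)\geqslant\eta\) for all
\(v\in(p,1)\), and
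\[
 \PP\bigl(\#\{i\in[n]:u_i>p\}<\delta n\bigr)\leqslant1/n.
\]
\end{enumerate}
Then
\begin{equation}\label{eq:criterion}
 \sup_{t\in\mathbb R}\PP(t-\eta<X\leqslant t)
 \leqslant\exp\bigl(-c_\alpha\sqrt{\log n}\bigr).
\end{equation}
\end{thm}

For fixed \(\zeta\), the set \(D_j^-\cap D_j^+\) is the product of the two
projections of \(D\). Thus \textup{(PM)} says that decoupling the first
\(j\) coordinates from the rest leaves a set of polynomial mass. We call
an index \(i\) \emph{heavy} if \(u_i>p\). Condition \textup{(HC)} supplies
many heavy coordinates, each of which can be lowered with a definite
effect on \(X\). The hypotheses of Theorem~\ref{thm:criterion} are in
force throughout Sections~\ref{sec:abel}--\ref{sec:stopping}.

\section{Transfer operators and Abel sums}\label{sec:abel}

An operator that acts only in the first \(j\) coordinates does not see the
constraint \(D_j^+\). We use this to bound the Abel sum of its iterates by
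the mass in \textup{(PM)}.

\subsection{Lowering a set of coordinates}

For \(S\subset[n]\), let \(\lambda_S:\Omega\to\Omega\) multiply the
coordinates \(u_i\), \(i\in S\), by \(\kappa\). For measurable
\(f\geqslant0\), set
\[
 \mathsf K_Sf(\omega'):=
 \begin{cases}
 \kappa^{-|S|}f(\omega),&\omega'=\lambda_S\omega,\\
 0,&\omega'\notin\lambda_S(\Omega).
 \end{cases}
\]
A function is \emph{\(j\)-adapted} if it does not depend on
\(u_{j+1},\dots,u_n\). A set is \(j\)-adapted if its indicator is.

\begin{lem}\label{lem:transfer}
Let \(f,g\geqslant0\) be measurable.
\begin{enumerate}[label=\textup{(\roman*)}]
\item \(\int g\,\mathsf K_Sf\dd\mu=\int(g\circ\lambda_S)f\dd\mu\).
\item If \(g\) does not depend on the coordinates in \(S\), then
\(\mathsf K_S(gf)=g\,\mathsf K_Sf\). If \(S\cap S'=\varnothing\), then
\(\mathsf K_{S\cup S'}=\mathsf K_S\mathsf K_{S'}\).
\item If \(S\subset[j]\) and \(f\) is \(j\)-adapted, so is
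\(\mathsf K_Sf\).
\item If \(E\) is decreasing, then
\(\mathsf K_S(\one_Ef)\leqslant\one_E\,\mathsf K_Sf\).
\end{enumerate}
\end{lem}

\begin{proof}
Part \textup{(i)} is a change of variables with Jacobian
\(\kappa^{|S|}\). Parts \textup{(ii)} and \textup{(iii)} follow from the
definition, and \textup{(iv)} holds because \(\lambda_S(E)\subset E\).
\end{proof}

\subsection{The Abel sum as a density bound}

\begin{pro}\label{prop:abel}
Fix \(j\in[n]\). Let \(\mathsf G=\sum_Sw_S\mathsf K_S\), where \(S\) runs
over the nonempty subsets of \([j]\) and the constants \(w_S\geqslant0\)
satisfy \(\sum_Sw_S\leqslant1\). Set
\begin{equation}\label{eq:abel}
 W:=\sum_{l=0}^\infty2^{-l}\,\mathsf G^l\one_{D_j^-}.
\end{equation}
\begin{enumerate}[label=\textup{(\roman*)}]
\item The function \(W\) is finite and \(j\)-adapted, \(W\geqslant1\) on
\(D_j^-\), and \(\EE W\leqslant2n^\alpha\).
\item For \(a>0\), the sets
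\(C_S:=\{\omega\in D_j^-:W(\lambda_S\omega)\leqslant e^aW(\omega)\}\)
are \(j\)-adapted, and
\[
 \sum_Sw_S\,\mathsf K_S\one_{C_S}\leqslant2e^a\qquad\text{on }\Omega.
\]
\end{enumerate}
\end{pro}

\begin{proof}
The \(l\)-th term of~\eqref{eq:abel} vanishes at \((\zeta,u)\) unless
\(u_1\cdots u_n<\kappa^l\), so the sum is finite. It is \(j\)-adapted by
Lemma~\ref{lem:transfer}\textup{(iii)}, and the term \(l=0\) gives the
lower bound. The indicator of \(D_j^+\) does not depend on
\(u_1,\dots,u_j\). By Lemma~\ref{lem:transfer}\textup{(i)}, therefore,
\(\int_{D_j^+}\mathsf Gf\dd\mu\leqslant\int_{D_j^+}f\dd\mu\) for all
\(f\geqslant0\). Since \(D\subset D_j^+\), condition \textup{(PM)} gives
\[
 \EE W\leqslant\int_{D_j^+}W\dd\mu
 \leqslant2\mu(D_j^-\cap D_j^+)\leqslant2n^\alpha.
\]

For \textup{(ii)}, adaptedness follows from \textup{(i)}. The sum to be
estimated vanishes outside \(D_j^-\), by
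Lemma~\ref{lem:transfer}\textup{(iv)}. On \(D_j^-\) we have
\(1\leqslant W<\infty\), and the definition of \(C_S\) gives
\(W\,\mathsf K_S\one_{C_S}\leqslant e^a\,\mathsf K_SW\). Multiply by
\(w_S\), sum over \(S\), and use
\(\mathsf GW=2(W-\one_{D_j^-})\leqslant2W\).
\end{proof}

\section{Locating a jump in a bounded sequence}\label{sec:jump}

This section is deterministic. We attach a small exceptional set of
positions to each positive sequence of controlled size. If the sequence is
multiplied by a large factor to the right of a typical position, that
position is exceptional for the old sequence or for the new one.

Let \(R\geqslant1\) be an integer and \(\Lambda:=3^R\). A \emph{triadic
interval} is a subset of \([\Lambda]\) of the form
\(\{b3^r+1,\dots,(b+1)3^r\}\), with integers \(b\geqslant0\) and
\(1\leqslant r\leqslant R\). Each \(i\in[\Lambda]\) lies in exactly \(R\)
of them. The left, middle and right thirds of a triadic interval \(P\) are
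denoted by \(P^-,P^0,P^+\).

Set \(H:=e^{600}\). For \(V\in[1,e^R]^\Lambda\) and
\(Q\subset[\Lambda]\), write \(V(Q):=\sum_{k\in Q}V_k\). A third \(Q\) of
\(P\) is \emph{light} if \(V(Q)<V(P)/H\). We call \(P\)
\emph{unbalanced} for \(V\) if it has a light third. Define
\[
\begin{aligned}
 \mathcal E(V)&:=\{i\in[\Lambda]: i\text{ lies in at least }R/12
   \text{ unbalanced triadic intervals}\},\\
 \mathcal E_0&:=\{i\in[\Lambda]: i\in P^0\text{ for fewer than }R/6
   \text{ triadic intervals }P\}.
\end{aligned}
\]

\begin{lem}\label{lem:exceptional}
We have \(|\mathcal E_0|\leqslant e^{-R/100}\Lambda\), and
\(|\mathcal E(V)|\leqslant e^{-R/100}\Lambda\) for every
\(V\in[1,e^R]^\Lambda\).
\end{lem}

\begin{proof}
Choose \(i\) uniformly by starting from \([\Lambda]\) and passing \(R\)
times to a uniformly chosen third. The number of middle thirds chosen is
binomial with parameters \(R\) and \(1/3\). By Hoeffding's inequality it is
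less than \(R/6\) with probability at most \(e^{-R/18}\).

Let \(N_1\) be the number of unbalanced intervals visited and \(N_2\) the
number of light thirds chosen. Along the descent, the \(V\)-mass of the
current interval decreases from at most \((3e)^R\leqslant e^{3R}\) to at
least one. Each light choice divides it by more than \(H\). Hence
\(N_2\leqslant R/200\).

At an unbalanced interval, a light third is chosen with conditional
probability at least \(1/3\). Since
\(\frac65(\frac23+\frac13\cdot\frac12)=1\), successive conditioning shows
that \((6/5)^{N_1}2^{-N_2}\) has mean at most one. By Markov's inequality,
\(N_1\geqslant R/12\) has probability at most
\[
 (5/6)^{R/12}\,2^{R/200}\leqslant e^{-R/100}.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:jump}
Let \(V,V'\in[1,e^R]^\Lambda\) and \(i\in[\Lambda]\). Suppose that every
triadic interval \(P\) with \(i\in P^0\) satisfies
\begin{equation}\label{eq:jump}
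 V'(P^-)=V(P^-),\qquad V'(P^+)>H^2\,V(P^+).
\end{equation}
Then \(i\in\mathcal E_0\cup\mathcal E(V)\cup\mathcal E(V')\).
\end{lem}

\begin{proof}
If such a \(P\) had no light third for either sequence, then
\[
 V'(P^+)\leqslant V'(P)\leqslant HV'(P^-)=HV(P^-)
 \leqslant HV(P)\leqslant H^2V(P^+),
\]
contrary to~\eqref{eq:jump}. So \(P\) is unbalanced for \(V\) or for
\(V'\). If \(i\notin\mathcal E_0\), there are at least \(R/6\) such
intervals, and at least half of them are unbalanced for the same sequence.
\end{proof}

\section{Lowering many coordinates at a fixed density bound}
\label{sec:doubling}

We construct random sets of \(2^s\) coordinates that can be lowered, off
an event of small probability, with a density bound independent of
\(s\). Joining two such sets squares the bound. Randomizing the position of
their union restores it.

Fix the parameters
\begin{equation}\label{eq: parameters}
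 L:=(\alpha+2)\log n,\quad a:=70\sqrt L,\quad R:=\lceil800a\rceil,\quad
 \Lambda:=3^R,\quad M:=e^{3a}.
\end{equation}
We take \(n\) so large that
\begin{equation}\label{eq:large-n}
 a\leqslant L,\qquad \max\{4,\,2R,\,\kappa^{-1}\}\leqslant e^a,\qquad
 \max\{e^{2a},\,2\Lambda\}\leqslant\sqrt n.
\end{equation}
The symbol \(\Av\) denotes the uniform average over a finite set.

\subsection{Blocks, patterns and selections}

A \emph{block of generation \(s\)} is an interval of \((2\Lambda)^s\)
consecutive integers in \([n]\). A \emph{pair of generation \(s\)} is a
union \(B=I^-\cup I^+\) of two adjacent such blocks, with \(I^-\) on the
left. A block of generation \(s+1\) is the disjoint union of \(\Lambda\)
pairs \(B_1,\dots,B_\Lambda\) of generation \(s\), listed from left to
right.

To each block or pair \(I\) we assign a family \(\Sigma(I)\) of subsets of
\(I\), called \emph{patterns}. A block of generation zero is a singleton
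and is its own only pattern. For a pair \(B=I^-\cup I^+\), and for a block
\(I=B_1\cup\dots\cup B_\Lambda\), set
\[
 \Sigma(B):=\{S^-\cup S^+:S^\pm\in\Sigma(I^\pm)\},\qquad
 \Sigma(I):=\bigsqcup_{i=1}^\Lambda\Sigma(B_i).
\]
By induction, the patterns of a block of generation \(s\) have \(2^s\)
elements, and all indices of the block lie in equally many patterns. We
write \(S[m]\) for the set of the \(m\) \emph{largest} elements of \(S\).
Patterns will be lowered from right to left.

\begin{defi}\label{def:selection}
Let \(I\) be a block or a pair, with largest element \(j\). A
\emph{selection with bound \(M'\)} on \(I\) is a family of \(j\)-adapted
measurable sets \(A_S\subset\Omega\), \(S\in\Sigma(I)\), such that
\begin{equation}\label{eq:selection}
 \Av_{S\in\Sigma(I)}\mathsf K_{S[m]}\one_{A_S}\leqslant M'
 \qquad\text{on }\Omega
\end{equation}
for every \(m\) between zero and the common size of the patterns. Its
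\emph{defect} is \(\Av_{S\in\Sigma(I)}\PP(\Omega\setminus A_S)\).
\end{defi}

\begin{lem}\label{lem:pair}
Suppose that the two blocks of a pair \(B=I^-\cup I^+\) have selections
with bound \(M\) and defect at most \(\varepsilon\). Then \(B\) has a
selection with bound \(M^2\) and defect at most \(2\varepsilon\).
\end{lem}

\begin{proof}
Let \(s\) be the generation. For \(S=S^-\cup S^+\), take
\(A_S:=A_{S^-}\cap A_{S^+}\). Adaptedness and the defect bound are
immediate. If \(m\leqslant2^s\), then \(S[m]=S^+[m]\), and the left side
of~\eqref{eq:selection} is at most \(M\).

If \(m=2^s+m'\), then \(S[m]=S^-[m']\cup S^+\). The set \(A_{S^-}\) does
not depend on the coordinates in \(I^+\), so
Lemma~\ref{lem:transfer}\textup{(ii)} gives
\[
 \mathsf K_{S[m]}\one_{A_S}
 =\mathsf K_{S^-[m']}\bigl(\one_{A_{S^-}}\,
   \mathsf K_{S^+}\one_{A_{S^+}}\bigr).
\]
The average over \(S^+\) is at most
\(M\,\mathsf K_{S^-[m']}\one_{A_{S^-}}\). Now average over \(S^-\).
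\end{proof}

\subsection{Randomizing the position}

\begin{pro}\label{prop:restore}
Let \(I=B_1\cup\dots\cup B_\Lambda\) be a block of generation \(s+1\).
Suppose that each \(B_i\) has a selection with bound \(M^2\) and defect at
most \(\varepsilon\). Then \(I\) has a selection with bound \(M\) and
defect at most \(\varepsilon+2^{s+1}e^{-a}\).
\end{pro}

\begin{proof}
Denote the given selections by \(\widetilde A_S\), \(S\in\Sigma(B_i)\).
They will be used only to estimate the new defect. For each
\(1\leqslant m\leqslant2^{s+1}\) we construct \((\max I)\)-adapted sets
\(A_S^m\) such that
\begin{equation}\label{eq:restore-goal}
 \Av_{S\in\Sigma(I)}\mathsf K_{S[m]}\one_{A_S^m}\leqslant M,\qquad
 \Av_{S\in\Sigma(I)}\PP(\widetilde A_S\setminus A_S^m)\leqslant e^{-a}.
\end{equation}
The sets \(A_S:=\bigcap_mA_S^m\) then form the required selection, the
case \(m=0\) of~\eqref{eq:selection} being trivial. From now on \(m\) is
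fixed.

\smallskip\noindent\emph{Construction.}
For \(k\in[\Lambda]\), let \(j_k:=\max B_k\) and
\[
 \mathsf G_k:=\frac1R\sum_{P:\,k\in P^+}\ \Av_{i\in P^0}\
   \Av_{S\in\Sigma(B_i)}\mathsf K_{S[m]},
\]
where \(P\) runs over the triadic intervals of \([\Lambda]\). The sum has
at most \(R\) terms, and it involves only indices \(i<k\). Hence
Proposition~\ref{prop:abel} applies to \(\mathsf G_k\) with \(j=j_k\).
Let \(W_k\) be its Abel sum. For \(i<k\) and \(S\in\Sigma(B_i)\), set
\[
 C_{k,S}:=\{\omega\in D_{j_k}^-:
   W_k(\lambda_{S[m]}\omega)\leqslant e^aW_k(\omega)\}.
\]
For \(S\in\Sigma(B_i)\), define
\[
 F_S:=\sum_{P:\,i\in P^0}\ \Av_{k\in P^+}\one_{C_{k,S}},\qquad
 A_S^m:=\{F_S\geqslant e^{-a}\}.
\]
These sets are \((\max I)\)-adapted.

\smallskip\noindent\emph{The density bound.}
Since \(|P^0|=|P^+|\), we can exchange the roles of \(i\) and \(k\) in the
averages. Proposition~\ref{prop:abel}\textup{(ii)} then gives
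\[
 \Av_{S\in\Sigma(I)}\mathsf K_{S[m]}F_S
 =\Av_{k\in[\Lambda]}\ \sum_{P:\,k\in P^+}\ \Av_{i\in P^0}\
   \Av_{S\in\Sigma(B_i)}\mathsf K_{S[m]}\one_{C_{k,S}}
 \leqslant2Re^a.
\]
As \(\one_{A_S^m}\leqslant e^aF_S\) and \(2Re^{2a}\leqslant M\), this proves
the first inequality in~\eqref{eq:restore-goal}.

\smallskip\noindent\emph{Rejection produces a jump.}
Set \(\theta:=a/(4L)\), so that \(\theta a=1225\). For \(\omega\in D\) and
\(k\in[\Lambda]\), let
\[
 V_k(\omega):=\min\{W_k(\omega),e^{2L}\}^\theta
 \in[1,e^{a/2}]\subset[1,e^R],
\]
and let \(\mathcal E(\omega)\) be the exceptional set of the sequence
\((V_k(\omega))_k\). This set does not depend on \(i\) or \(S\). Put
\(D_*:=\{\omega\in D:W_k(\omega)\leqslant e^L\text{ for all }k\}\). By
Proposition~\ref{prop:abel}\textup{(i)} and~\eqref{eq:large-n},
\begin{equation}\label{eq:Dstar}
 \PP(D\setminus D_*)\leqslant2\Lambda n^\alpha e^{-L}
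 \leqslant1/n\leqslant e^{-2a}.
\end{equation}
We claim that, for \(S\in\Sigma(B_i)\) and
\(\omega\in D_*\setminus A_S^m\),
\begin{equation}\label{eq:located}
 i\in\mathcal E_0\cup\mathcal E(\omega)
   \cup\mathcal E(\lambda_{S[m]}\omega).
\end{equation}

Write \(\omega'=\lambda_{S[m]}\omega\in D\), \(V_k=V_k(\omega)\) and
\(V_k'=V_k(\omega')\). Let \(P\) be a triadic interval with \(i\in P^0\).
For \(k\in P^-\), the function \(W_k\) is \(j_k\)-adapted and \(S\) lies
to the right of \(j_k\). Thus \(V'(P^-)=V(P^-)\).

Next, let \(Q:=\{k\in P^+:\omega\in C_{k,S}\}\). Because
\(F_S(\omega)<e^{-a}\), we have \(|Q|<e^{-a}|P^+|\), and so
\[
 V(Q)\leqslant e^{-a/2}|P^+|\leqslant\tfrac12V(P^+).
\]
For \(k\in P^+\setminus Q\), we have \(W_k(\omega')>e^aW_k(\omega)\). Also
\(e^aW_k(\omega)\leqslant e^{2L}\), since \(\omega\in D_*\). Therefore
\(V_k'\geqslant e^{\theta a}V_k\), and summation gives
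\[
 V'(P^+)\geqslant\tfrac12e^{1225}\,V(P^+)>H^2\,V(P^+).
\]
Lemma~\ref{lem:jump} now proves~\eqref{eq:located}.

\smallskip\noindent\emph{The defect.}
Sample \(\omega\) from \(\PP\) and, independently, \(S\) uniformly from
\(\Sigma(I)\). The index \(i\) with \(S\in\Sigma(B_i)\) is uniform on
\([\Lambda]\). By Lemma~\ref{lem:exceptional}, each of the events
\(i\in\mathcal E_0\) and \(i\in\mathcal E(\omega)\) has probability at most
\(e^{-R/100}\leqslant e^{-8a}\).

For the third set in~\eqref{eq:located}, use
Lemma~\ref{lem:transfer}\textup{(i)},~\textup{(iv)} and the bound \(M^2\)
of the given selections:
\[
\begin{aligned}
 &\Av_{i}\Av_{S\in\Sigma(B_i)}
  \PP\bigl(\omega\in\widetilde A_S,\
      i\in\mathcal E(\lambda_{S[m]}\omega)\bigr)\\
 &\qquad\leqslant\Av_i\int_D\one_{\{i\in\mathcal E(\omega')\}}
   \Av_{S\in\Sigma(B_i)}
   \mathsf K_{S[m]}\one_{\widetilde A_S}(\omega')\dd\mu(\omega')\\
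 &\qquad\leqslant M^2\int_D\frac{|\mathcal E(\omega')|}{\Lambda}
   \dd\mu(\omega')\leqslant e^{6a}e^{-8a}.
\end{aligned}
\]
Together with~\eqref{eq:Dstar}, these estimates bound the second average
in~\eqref{eq:restore-goal} by \(4e^{-2a}\leqslant e^{-a}\).
\end{proof}

\begin{pro}\label{prop:selection}
Every block of generation \(s\) has a selection with bound \(M\) and
defect at most \(s2^se^{-a}\).
\end{pro}

\begin{proof}
For \(s=0\), take \(A_S=\Omega\) and use \(\kappa^{-1}\leqslant M\). If the
assertion holds for generation \(s\), then Lemma~\ref{lem:pair} and
Proposition~\ref{prop:restore} give bound \(M\) for generation \(s+1\),
with defect at most
\(2s2^se^{-a}+2^{s+1}e^{-a}=(s+1)2^{s+1}e^{-a}\).
\end{proof}

\section{A stopping rule and the proof of the criterion}
\label{sec:stopping}

A selection lowers many coordinates at a density cost \(M\), which is
still large. For~\eqref{eq:criterion} we need to lower one heavy coordinate
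at a cost close to one. To this end we scan a row of blocks from left to
right and stop at a random one. The stopping probabilities are chosen so
that the coordinates in this block can be represented as a partly lowered
pattern. We then continue lowering that pattern by one heavy coordinate.

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Retain the parameters of Section~\ref{sec:doubling}, and set
\[
 s:=\Bigl\lfloor\frac{\log n}{2\log(2\Lambda)}\Bigr\rfloor,\qquad
 \ell:=(2\Lambda)^s\leqslant\sqrt n,\qquad J:=2^s,\qquad
 b:=\lfloor n/\ell\rfloor.
\]
For large \(n\) we have \(800a\leqslant\log(2\Lambda)\leqslant900a\). In
particular \(s\leqslant L/(1600a)\leqslant a/4\). Consequently, for some
\(c'>0\) depending only on \(\alpha\),
\begin{equation}\label{eq:J}
 e^{c'\sqrt{\log n}}\leqslant J\leqslant e^a,\qquad
 s2^se^{-a}\leqslant e^{-a/2}.
\end{equation}
For \(i\in[b]\), let \(I_i:=\{(i-1)\ell+1,\dots,i\ell\}\). By
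Proposition~\ref{prop:selection}, this block has a selection \((A_S)\) with
bound \(M\) and defect at most \(e^{-a/2}\).

\smallskip\noindent\emph{Partly lowered patterns.}
Let \(g_*:=\lceil\delta J/4\rceil\leqslant J\). For \(S\in\Sigma(I_i)\), let
\(A_S'\) be the set of \(\omega\in A_S\) for which \(S\) contains at least
\(g_*\) heavy indices. For \(\omega\in A_S'\) and
\(0\leqslant g\leqslant g_*\), let \(m_g(\omega,S)\) be the least \(m\)
such that \(S[m]\) contains \(g\) heavy indices, and put
\[
 \Psi_{S,g}\,\omega:=\lambda_{S[m_g(\omega,S)]}\,\omega.
\]
For \(g<g_*\), the passage from \(\Psi_{S,g}\omega\) to
\(\Psi_{S,g+1}\omega\) multiplies some previously unchanged coordinates by
\(\kappa\), and one of these is heavy. With
\(E_t:=D\cap\{X\leqslant t\}\), condition \textup{(HC)} therefore gives
\begin{equation}\label{eq:advance}
 \Psi_{S,g}\,\omega\in E_t\quad\Longrightarrow\quad
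 \Psi_{S,g+1}\,\omega\in E_{t-\eta}.
\end{equation}

Define the \(i\ell\)-adapted functions
\[
 f_{i,g}:=\sum_{m=0}^J\ \Av_{S\in\Sigma(I_i)}
   \mathsf K_{S[m]}\one_{\{\omega\in A_S':\,m_g(\omega,S)=m\}}.
\]
By~\eqref{eq:selection}, \(f_{i,g}\leqslant(J+1)M\). By
Lemma~\ref{lem:transfer}\textup{(i)}, every measurable \(\phi\geqslant0\)
satisfies
\begin{equation}\label{eq:pushforward}
 \int\phi f_{i,g}\dd\mu
 =\Av_{S\in\Sigma(I_i)}\int_{A_S'}\phi\circ\Psi_{S,g}\dd\mu.
\end{equation}

\smallskip\noindent\emph{The stopping rule.}
Set \(\rho:=((J+1)^2M)^{-1}\) and \(r:=n^{-2/g_*}\), and let
\[
 h_i:=\rho\sum_{g=0}^{g_*}r^gf_{i,g}\in[0,1],\qquad
 \sigma_i:=\prod_{i'<i}(1-h_{i'}).
\]
Here \(h_i\) is the probability of stopping at \(I_i\) once it is reached,
and \(\sigma_i\) is the probability of reaching it. The identity
\(1=\sigma_{b+1}+\sum_{i\leqslant b}\sigma_ih_i\) yields
\begin{equation}\label{eq:decomposition}
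 \PP(X\leqslant t)=\int_{E_t}\sigma_{b+1}\dd\mu
   +\sum_{g=0}^{g_*}r^g\beta_g(t),\qquad
 \beta_g(t):=\rho\sum_{i=1}^b\int_{E_t}\sigma_if_{i,g}\dd\mu.
\end{equation}
The function \(\sigma_i\) does not depend on the coordinates in \(I_i\), so
\(\sigma_i\circ\Psi_{S,g}=\sigma_i\) for \(S\in\Sigma(I_i)\). It follows
from~\eqref{eq:advance} and~\eqref{eq:pushforward} that
\[
 \beta_g(t)\leqslant\beta_{g+1}(t-\eta),\qquad 0\leqslant g<g_*.
\]
For the last term, \(\rho f_{i,g_*}\leqslant1\) gives
\(r^{g_*}\beta_{g_*}(t)\leqslant n^{-2}b\leqslant1/n\). Applying
\eqref{eq:decomposition} at \(t\) and at \(t-\eta\), we obtain
\[
 \PP(X\leqslant t)\leqslant\EE\sigma_{b+1}+\frac1n
   +r^{-1}\PP(X\leqslant t-\eta).
\]
By~\eqref{eq:J}, \(r^{-1}-1\leqslant16\log n/(\delta J)\) for large \(n\).
Hence, uniformly in \(t\),
\begin{equation}\label{eq:almost}
 \PP(t-\eta<X\leqslant t)
 \leqslant\EE\sigma_{b+1}+\frac1n+\frac{16\log n}{\delta J}.
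\end{equation}

\smallskip\noindent\emph{The probability of not stopping.}
Fix \(\omega\) with at least \(\delta n\) heavy indices. For large \(n\),
at least \(3\delta n/4\) of them lie in \(I_1\cup\dots\cup I_b\). Choose
\(i\in[b]\) and \(S\in\Sigma(I_i)\) uniformly. All indices of this union
are equally likely to belong to \(S\), so the expected proportion of heavy
indices in \(S\) is at least \(3\delta/4\). Thus \(S\) has at least \(g_*\)
heavy indices for a proportion at least \(\delta/2\) of the choices.

By the defect bound and Markov's inequality,
\(\Av_i\Av_S\one_{\Omega\setminus A_S}\leqslant\delta/4\) outside an event
of probability at most \(4e^{-a/2}/\delta\). On the intersection of the two
good events,
\[
 \sum_{i=1}^bf_{i,0}=\sum_{i=1}^b\Av_{S\in\Sigma(I_i)}\one_{A_S'}
 \geqslant\frac{\delta b}4.
\]
Now \(\sigma_{b+1}\leqslant\exp(-\rho\sum_if_{i,0})\), and
\(\rho b\geqslant n^{1/3}\) for large \(n\) by~\eqref{eq:J}. Using
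\textup{(HC)} once more, we conclude that
\[
 \EE\sigma_{b+1}\leqslant\frac1n+\frac4\delta e^{-a/2}
   +\exp\bigl(-\delta n^{1/3}/4\bigr).
\]
Insert this in~\eqref{eq:almost}. In view of~\eqref{eq:J}, the
bound~\eqref{eq:criterion} follows for large \(n\) with
\(c_\alpha=\tfrac12\min\{c',1\}\). Each largeness condition on \(n\)
involved only \(\alpha\), \(\kappa\) and \(\delta\).
\end{proof}

\section{Verification for first- and last-passage percolation}
\label{sec:verification}

We represent the weights by uniform variables, and take for \(D\) the set
of pairs formed by a path and an environment in which that path is optimal.
Uniqueness of optimal paths gives \textup{(PM)}, and subcriticality gives
\textup{(HC)}.

\subsection{Optimal paths}\label{sec:optimal}

We use the following estimate of
Kesten~\cite[Proposition~5.8]{K86}; see also~\cite[Chapter~4]{ADH}.

\begin{thm}\label{thm:kesten}
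Let the edges of \(\mathbb Z^d\) be open independently with probability
\(p<p_c\), and closed otherwise. There are \(\delta\in(0,1)\) and
\(c,C>0\) with the following property. For every \(n\), with probability at
least \(1-Ce^{-cn}\), each self-avoiding path of \(n\) edges starting at the
origin has at least \(\delta n\) closed edges.
\end{thm}

Let \(\nu\) be admissible, with distribution function \(F\) and quantile
function \(q(v):=\inf\{t:F(t)\geqslant v\}\). Realize the weights as
\(t_e=q(U_e)\), where the \(U_e\) are independent and uniform on \((0,1)\).
Choose \(\eta>0\) and \(p\) with \(F(t_0+2\eta)<p<p_c\), and set
\(\kappa:=F(t_0+\eta)\in(0,1)\). Since \(q(v)\leqslant t\) is equivalent to
\(v\leqslant F(t)\),
\begin{equation}\label{eq:gain}
 q(\kappa v)\leqslant t_0+\eta,\qquad q(v)>t_0+2\eta
 \qquad\text{for }v\in(p,1).
\end{equation}
We apply Theorem~\ref{thm:kesten} with an edge declared closed when
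\(U_e>p\).

The \emph{score} of a path \(\gamma\) in the environment \(U\) is
\[
 \tau_U(\gamma):=\sum_{e\in\gamma}\bigl(q(U_e),U_e\bigr)\in\mathbb R^2.
\]
Scores are compared lexicographically. A self-avoiding path is
\emph{optimal} if its score is strictly less than that of every other
self-avoiding path with the same endpoints. In every environment, two
vertices are joined by at most one optimal path.

Closed edges have weight at least \(2\eta\). By Theorem~\ref{thm:kesten} and
the Borel--Cantelli lemma, almost surely only finitely many self-avoiding
paths from the origin have passage time below any given bound. Distinct
paths from \(0\) to \(x\) have distinct edge sets, and so almost surely
distinct scores. Hence an optimal path \(\Gamma\) from \(0\) to \(x\) exists
almost surely. It is a geodesic, and this is our tie-breaking rule.

\begin{lem}\label{lem:optimal}
Let \(\gamma\) be optimal in an environment \(U\).
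\begin{enumerate}[label=\textup{(\roman*)}]
\item It remains optimal if variables on \(\gamma\) are decreased and
variables off \(\gamma\) are increased.
\item Every subpath of \(\gamma\) is optimal in \(U\).
\end{enumerate}
\end{lem}

\begin{proof}
For a competitor \(\gamma'\), the common edges cancel in
\(\tau_U(\gamma')-\tau_U(\gamma)\). The changes in \textup{(i)} do not
decrease either component of this difference.

For \textup{(ii)}, suppose that a subpath can be replaced by a different
one whose score is no larger. If the resulting walk is self-avoiding, it
contradicts the optimality of \(\gamma\). Otherwise erase its loops. Every
edge has positive score, so this gives a self-avoiding path of strictly
smaller score, again a contradiction.
\end{proof}

\subsection{The mass bound and the main theorems}

Let \(n:=|x|\). A self-avoiding path \(\gamma\) from \(0\) to \(x\) has at
least \(n\) edges; call the first ones \(e_1,\dots,e_n\). Let \(\Omega\) be
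the set of all pairs \((\gamma,U)\), and let \(\mu\) be the product of
counting measure and the law of \(U\). This has the form required in
Section~\ref{sec:criterion}, with
\[
 u:=(U_{e_1},\dots,U_{e_n}),\qquad
 \zeta:=\bigl(\gamma,(U_e)_{e\notin\{e_1,\dots,e_n\}}\bigr).
\]
Set
\[
 D:=\{(\gamma,U):\gamma\text{ is optimal in }U\}.
\]
This set is decreasing by Lemma~\ref{lem:optimal}\textup{(i)}. The
restriction of \(\mu\) to \(D\) is the law of \((\Gamma,U)\), so
\(\mu(D)=1\).

\begin{pro}\label{prop:mass}
For every environment \(U\) and every \(j\in[n]\),
\[
 \#\{\gamma:(\gamma,U)\in D_j^-\cap D_j^+\}\leqslant(2n+1)^d.
\]
\end{pro}

\begin{proof}
Let \((\gamma,U)\in D_j^-\cap D_j^+\). Let \(y\) be the vertex reached by
\(\gamma\) after \(j\) steps, and split \(\gamma\) there into an initial
part \(\gamma^-\) and a final part \(\gamma^+\).

Because \((\gamma,U)\in D_j^-\), the path \(\gamma\) is optimal in an
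environment \(U'\) that differs from \(U\) only on
\(e_{j+1},\dots,e_n\). By Lemma~\ref{lem:optimal}\textup{(i)}, we may replace
\(U'\) by \(\min\{U,U'\}\) and assume that \(U'\leqslant U\). The subpath
\(\gamma^-\) is optimal in \(U'\). Passing from \(U'\) to \(U\) only
increases variables off \(\gamma^-\), so \(\gamma^-\) is optimal in \(U\).
The same argument with \(D_j^+\) and the edges \(e_1,\dots,e_j\) shows that
\(\gamma^+\) is optimal in \(U\).

Thus \(U\) and \(y\) determine \(\gamma\). Since \(|y|\leqslant n\), there
are at most \((2n+1)^d\) choices of \(y\).
\end{proof}

\begin{proof}[Proof of Main Theorems~\ref{thm:variance}
and~\ref{thm:small-ball}]
Integrating Proposition~\ref{prop:mass} over \(U\) gives \textup{(PM)} with
\(\alpha=d+1\), for large \(n\). Condition \textup{(HC)} follows
from~\eqref{eq:gain} and Theorem~\ref{thm:kesten}, applied to the first
\(n\) edges of \(\Gamma\).

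An \(\mathcal F_x\)-measurable variable \(Y\) is a function of \(\zeta\).
So is the total weight of the edges of \(\Gamma\) after the \(n\)-th.
Therefore \(X:=T(0,x)-Y\) has the form required in
Theorem~\ref{thm:criterion}. Put \(c_d:=c_\alpha/3\) with \(\alpha=d+1\), and
\(w:=\exp(c_d\sqrt{\log n})\). Covering \([-w,w]\) by half-open intervals of
length \(\eta\), we find for large \(n\) that
\[
 \PP(|X|\leqslant w)\leqslant(2w/\eta+2)\,w^{-3}\leqslant w^{-1}.
\]
This is~\eqref{eq:small-ball}. If \(T(0,x)\) is square-integrable, take
\(Y=\EE T(0,x)\) to obtain
\(\Var T(0,x)\geqslant w^2(1-w^{-1})\geqslant w\).
\end{proof}

\subsection{Directed last-passage percolation}

\begin{proof}[Proof of Theorem~\ref{thm:lpp}]
Let \(F\) and \(q\) now be the distribution and quantile functions of
\(-\xi_v\), and write \(-\xi_v=q(U_v)\). A directed path
\(\gamma=(0,v_1,\dots,v_n)\) from \(0\) to \(x\) has exactly \(n=|x|\) steps.
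Call a directed path optimal if the sum of \(q(U_v)\) over its vertices,
the first excluded, is strictly less than for every other directed path
with the same endpoints. Since \(F\) is continuous, an optimal path from
\(0\) to \(x\) exists almost surely, and its sum is \(-T^\uparrow(x)\).

Define \(\Omega\), \(\mu\) and \(D\) as before, with \(u_i:=U_{v_i}\). Both
parts of Lemma~\ref{lem:optimal} hold, and no loops arise in the proof.
The proof of Proposition~\ref{prop:mass} then applies with vertices in
place of edges. It gives \textup{(PM)} with \(\alpha=d+1\).

For \textup{(HC)}, take \(\kappa=\delta=1/2\) and \(p=(4d)^{-2}\). There are
at most \(d^n\) directed paths. Hence the probability that one of them has
\(n/2\) or more of its variables \(u_i\) in \((0,p]\) is at most
\(d^n2^np^{n/2}=2^{-n}\). As \(F\) is uniformly continuous, there is
\(\eta>0\) with \(F(t+\eta)-F(t)\leqslant p/2\) for all \(t\). For
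\(z\in(p,1)\) we have \(F(q(z))-F(q(z/2))=z/2>p/2\), and so
\(q(z)-q(z/2)>\eta\).

Theorem~\ref{thm:criterion} thus applies to \(X:=Y-T^\uparrow(x)\), and we
conclude as in the preceding proof.
\end{proof}

\end{document}
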